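# The monodromy conjecture for Newton nondegenerate singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local $p$-adic and topological monodromy conjectures for all Newton nondegenerate hypersurface singularities, in every dimension. We also prove the strong (Bernstein–Sato) forms of both conjectures for a general polynomial with any prescribed support. The Newton polyhedron need not be simplicial, convenient or nonresonant.

## 1. Introduction

Let $f=\sum_{m\in A}c_mx^m\in\mathbb C[x_1,\dots,x_n]$ be nonzero, with support $A$ and $f(0)=0$. Its Newton polyhedron is $\Gamma_+=\operatorname{conv}(A)+\mathbb R^n_{\ge0}$. It is *nondegenerate* if, for every compact face $G$, the polynomial $f_G=\sum_{m\in G}c_mx^m$ has no critical point on $(\mathbb C^\times)^n$.

A *nearby eigenvalue* of $f$ is an eigenvalue of the Milnor monodromy at points of $f^{-1}(0)$ arbitrarily close to $0$, the point $0$ being allowed. We write $b_{f,0}(s)$ and $Z_{\rm top}(s)$ for the local Bernstein–Sato polynomial and the local topological zeta function at $0$.

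Now let $f$ have coefficients in the ring of integers $\mathcal O$ of a $p$-adic field, with maximal ideal $\mathfrak p$ and residue field $\mathbb F_q$. For a character $\chi$ of $\mathcal O^\times$, Igusa's local zeta function is
$$Z(s,\chi)=\int_{\mathfrak p^n}\chi(\operatorname{ac}f(x))\,|f(x)|^s\,dx .$$
We say that $f$ has *good reduction* if its coefficients at the vertices of $\Gamma_+$ are units and, for every compact face $G$, the reduction $\bar f_G$ has no critical point on $(\overline{\mathbb F}_q^\times)^n$. A nondegenerate polynomial over a number field has good reduction at almost all primes.

The **monodromy conjecture** of Igusa and Denef–Loeser concerns a pole $s_0$ of $Z_{\rm top}$, or of $Z(s,\chi)$ at almost any prime. It predicts that $\exp(2\pi i\operatorname{Re}s_0)$ is a nearby eigenvalue. The **strong monodromy conjecture** predicts that $b_{f,0}(\operatorname{Re}s_0)=0$.

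### Previous results

Both conjectures hold for $n=2$ [L88]. For nondegenerate $f$, the eigenvalue form was known in these cases:

- $n=3$: Lemahieu–Van Proeyen [LV] (topological) and Bories–Veys [BV] ($p$-adic);
- $n=4$, topological only: Esterov–Lemahieu–Takeuchi [ELT];
- large dilates of convenient polyhedra: Budur–van der Veer [BvV];
- simplicial Newton polyhedra in all dimensions, even motivically: Larson–Payne–Stapledon [LPS].

As [LPS] points out, even the topological conjecture for isolated nondegenerate singularities remained open. The strong form for nondegenerate $f$ was known under Loeser's nonresonance hypotheses [L90]. For arbitrary $f$ it is known for poles of order $n$ [NX] and $n-1$ [E]. The introduction of [E] gives a recent summary.

### New results

In §2 we attach to $\Gamma_+$ an explicit finite set $\mathcal P\subset\mathbb Q$.

**Theorem.**

- **(A)** If $f$ has good reduction, the real part of every pole of every $Z(s,\chi)$ lies in $\mathcal P$. If $f$ is nondegenerate over $\mathbb C$, every pole of $Z_{\rm top}$ lies in $\mathcal P$.
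- **(B)** For every support $A$, there is a dense Zariski-open set $\Omega\subset\mathbb C^A$ such that, if $(c_m)\in\Omega$, every element of $\mathcal P$ is a root of $b_{f,0}$.
- **(C)** If $f$ is nondegenerate and $s_0\in\mathcal P$, then $\exp(2\pi is_0)$ is a nearby eigenvalue of $f$.

**Corollary.** *The local $p$-adic and topological monodromy conjectures hold for every nondegenerate polynomial. Their strong forms hold for a general polynomial with any given support.*

We do not prove the motivic conjecture in the Grothendieck ring of varieties, nor the strong form for nondegenerate coefficients outside $\Omega$.

### Method

A related cancellation appears in Lê's work on the Kontsevich–Soibelman identity [Lê, §§3–4]. He sorts arcs by the cones dual to faces that lean on compact faces. A $\mathbb G_m$-symmetry then makes alternating sums $\sum_{I\subset M}(-1)^{|I|}$ vanish. We use a fan of the same kind, and our cancellation comes from a Koszul complex. A $\mathbb G_m$-action reduces the cancellation of poles to exactness of that complex at fixed points.

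Our "leaves" are the $UB_1$ apices of [LPS], and Lemma 1 adapts their self-intersection argument. The series in §3 are the Gamma series of [GZK], in the cohomology-valued form of [BH]. The weighted lattice sums in §5 are of the type studied in [MS]. The use of intersection cohomology in §6 follows [DL91].

## 2. The fan and the set $\mathcal P$

Let $\mathcal V$ be the set of vertices of $\Gamma_+$. Let $\mathcal U$ be the set of unit vectors $e_j$ whose axis does not meet $\Gamma_+$. Put $\mathcal G=\mathcal V\cup\mathcal U$ and $\mathbf 1=(1,\dots,1)$. For a linear form $a$, put $\nu(a)=\langle a,\mathbf 1\rangle$ and $N(a)=\min_{m\in A}\langle a,m\rangle$.

Fix numbers $0<\varepsilon_j<1$, and for $k\ge1$ set
$$Q_k=\{a:\ \langle a,m\rangle\ge k\ \ (m\in\mathcal V),\quad a_j\ge\varepsilon_j\ \ (e_j\in\mathcal U)\}.$$
After scaling $\varepsilon$ down, every inequality defines a facet, and the normal fan $\Delta$ of $Q_k$ is independent of $k\ge1$. Its support is $\mathbb R^n_{\ge0}$, and its rays are generated by $\mathcal G$.

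The cones with no generator in $\mathcal U$ are $\{0\}$ and the cones over compact faces of $\Gamma_+$. We call them *compact cones*.

The support function of $Q_k$ has the form $\phi_k=k\phi+\eta$. Here $\phi$ and $\eta$ are linear on each cone of $\Delta$, with
$$\phi|_{\mathcal V}=1,\qquad \phi|_{\mathcal U}=0,\qquad \eta|_{\mathcal V}=0,\qquad \eta(e_j)=\varepsilon_j .$$
The functions $\phi_k$ are concave, and hence so is $\phi=\lim\phi_k/k$.

A *simplex* is a linearly independent set $\sigma\subset\mathcal G$ contained in a cone of $\Delta$. The smallest such cone is its *carrier*. We write $\operatorname{supp}\sigma$ for the set of coordinates that are nonzero on $\sigma$.

- A coordinate $\ell$ is *private* to $m\in\sigma$ if $m_\ell=1$ and $g_\ell=0$ for all other $g\in\sigma$.
- For $K\subset[n]$, a *$K$-leaf* of $\sigma$ is an element of $\sigma\cap\mathcal V$ with exactly one private coordinate in $K$. A *leaf* is an $[n]$-leaf.
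- The simplex $\sigma$ is *diagonal* if $\mathbf 1=\sum_{g\in\sigma}\beta_gg$ for some $\beta_g\in\mathbb Q$. We then put $\alpha(\sigma)=\sum_{m\in\sigma\cap\mathcal V}\beta_m$. This is the value at $\mathbf 1$ of the linear extension of $\phi$ from the carrier.

**Definition.** $\mathcal P=\{-1\}\cup\{-\alpha(\sigma):\sigma\text{ is a diagonal simplex with no leaf}\}$.

A *triangulation* $S$ is a simplicial refinement of $\Delta$ with the same rays, viewed as a set of simplices. Its toric variety $X_S$ is proper over $\mathbb A^n$. We write $O_\sigma$, $V(\sigma)$ and $U_\sigma$ for orbits, orbit closures and affine charts. The variety $V(\sigma)$ is complete if $\operatorname{supp}\sigma=[n]$.

We use the orbifold structure on $X_S$ given by the vectors $\mathcal G$, with Cox coordinates $u_g$. The coordinates of $\mathbb A^n$ pull back to $z_\ell=\prod_gu_g^{g_\ell}$. Hence, for $m\in\sigma$,
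$$\partial z_\ell/\partial u_m\text{ is nowhere zero on }O_\sigma\text{ if }\ell\text{ is private to }m,\text{ and vanishes on }O_\sigma\text{ otherwise.}\tag{1}$$
The classes $D_g=[u_g=0]\in H^2(X_S,\mathbb Q)$ satisfy $\sum_gg_\ell D_g=0$ for every $\ell$. Also $\prod_{g\in I}D_g=0$ whenever $I\notin S$.

## 3. Proof of (B)

Regard the $c_m$ as indeterminates, and let $b(s)$ be the local Bernstein–Sato polynomial of $f$ at $0$ over $\mathbb Q(c)$. Oaku's algorithm for $b$ commutes with specialization outside a proper closed set (see [Ley], [Ba]). So $b_{f,0}=b$ on a dense Zariski-open set $\Omega\subset\mathbb C^A$.

Clearing denominators gives
$$h(c,x)\,b(s)f^s=P(c,x,\partial_x,s)f^{s+1},\qquad h(c,0)\ne0,\tag{2}$$
with $h$ and $P$ polynomial. Always $b(-1)=0$. Let $\sigma_0$ be a diagonal simplex with no leaf, and put $\alpha=\alpha(\sigma_0)$. We must show that $b(-\alpha)=0$.

### An intersection number

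Slightly lower the right-hand sides of the inequalities of $Q_1$ indexed by $g\notin\sigma_0$, and then perturb all right-hand sides generically. This gives a simple polyhedron $\{a:\langle a,g\rangle\ge\omega_g\}$ whose normal fan is a triangulation $S$ containing $\sigma_0$.

Choose $\sigma\in S$ maximal among the leafless simplices containing $\sigma_0$. It is diagonal, with $\alpha(\sigma)=\alpha$. Let $M$ be the set of $m\in\sigma\cap\mathcal V$ that have a private coordinate. Each $m\in M$ has at least two private coordinates, and has $\beta_m=1$.

**Lemma 1.** *We have $\dim V(\sigma)=|M|$ and $\int_{V(\sigma)}\prod_{m\in M}D_m\neq0$.*

*Proof.* For $m\in M$, consider the section $s_m=\sum_\ell\gamma_\ell z_\ell/u_m$ of $\mathcal O(-D_m)$, where $\ell$ runs over the private coordinates of $m$. Each sum has at least two terms, so we can choose nonzero constants $\gamma_\ell$ for which all the $s_m$ vanish at a given point of $O_\sigma$. Let $Y\subset V(\sigma)$ be their common zero locus.

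Any $\sigma'\supsetneq\sigma$ in $S$ has a leaf $m$. Since $\operatorname{supp}\sigma=[n]$, this leaf lies in $M$. By (1), $s_m$ is nowhere zero on $O_{\sigma'}$. Thus the complete variety $Y$ lies in the affine variety $O_\sigma$, so it is finite. It is nonempty, so $\dim V(\sigma)\le|M|$.

Conversely, each $m\in M$ gives a linear form $e_\ell^*-e_{\ell'}^*$ vanishing on $\sigma$, and these forms are independent. So $\dim V(\sigma)=|M|$. The integral of $\prod_{m\in M}(-D_m)$ is then the positive orbifold length of $Y$. ∎

### A Gamma series

Put $\bar A=A\sqcup\mathcal U$ and $J=\{j:e_j\in\sigma\}$. Let $\tilde\beta_g=\beta_g$ for $g\in\sigma\cap\mathcal V$, and $\tilde\beta_g=0$ for all other $g\in\bar A$. Set
$$w=\sum_g\tilde\beta_gg,\qquad \sigma_+=\{g:\tilde\beta_g\in\mathbb Z_{>0}\},\qquad\rho=(\sigma\setminus\sigma_+)\cup M .$$
Then $w_\ell=1$ for $\ell\notin J$, and $e_j\in\rho$ for $j\in J$.

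We claim that $\operatorname{supp}\rho=[n]$. If $\ell\notin\operatorname{supp}\rho$, then $1=\sum_{m\in\sigma_+}\beta_mm_\ell$. This forces $\ell$ to be private to an element of $M\subset\rho$, a contradiction. So $V(\rho)$ is complete.

Introduce variables $\tau$ and $y_j$ (for $e_j\in\mathcal U$). Put $X_m=\tau c_m$ for $m\in A$, and $X_{e_j}=y_j$. Put $D_m=0$ for $m\in A\setminus\mathcal V$. For $v\in w+\mathbb Z^n$, define
$$\Phi_v=\sum_l X^l\int_{V(\rho)}\prod_{g\in\bar A}\frac{\exp(D_g\log X_g)}{\Gamma(1+l_g+D_g)},$$
where $l$ runs over the elements of $-\tilde\beta+\mathbb Z^{\bar A}$ with $\sum l_gg=-v$.

This is a formal sum of monomials in $\tau,c,y$, whose coefficients are polynomials in their logarithms. Differential operators with Laurent polynomial coefficients act on such sums. The functional equation of $\Gamma$ and the relations $\sum g_\ell D_g=0$ give
$$\partial_{X_g}\Phi_v=\Phi_{v+g},\qquad v_\ell\Phi_v+\sum_gg_\ell X_g\Phi_{v+g}=0.\tag{3}$$

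Put $|l|=-\sum_{m\in A}l_m$ and $\|l\|=|l|-\sum_j\varepsilon_jl_{e_j}$. The exponent of $\tau$ in $X^l$ is $-|l|$.

**Lemma 2.** *Let $u\in\mathbb Z^n$.*

1. *If $u_\ell\ge0$ for all $\ell\notin J$, every nonzero term of $\Phi_{w+u}$ has $|l|\ge\alpha$.*
2. *If $u\ge0$ and $u\neq0$, every nonzero term of $\Phi_{w+u}$ has $\|l\|>\alpha$.*
3. *Let $\Phi^\circ$ be the part of $\Phi_w$ with $|l|=\|l\|=\alpha$. Then $h(c,0)\Phi^\circ\neq0$.*

*Proof.* If $l_g$ is a negative integer, then $1/\Gamma(1+l_g+D_g)$ is $D_g$ times a unit. Otherwise it is a unit. Non-integral $l_g$ occur only for $g\in\rho$. So for every nonzero term, the set $\rho\cup\{g:l_g\notin\mathbb Z_{\ge0}\}$ lies in a maximal simplex $\kappa\in S$.

Let $a$ and $a'$ be the linear forms that agree on $\kappa$ with $\phi$ and $\phi_1$ respectively. By concavity, $a\ge0$, $a'>0$, and both forms are at least $1$ on $A$. Also $a_j=0$ for $j\in J$. Since $l_g\ge0$ outside $\kappa$, we get
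$$|l|\ge\langle a,w+u\rangle,\qquad\|l\|\ge\langle a',w+u\rangle .$$
Both forms equal $1$ on $\rho\cap\mathcal V$, and $\beta_m>0$ on $\sigma\setminus\rho$. Hence $\langle a,w\rangle\ge\alpha$ and $\langle a',w\rangle\ge\alpha$. This proves (1) and (2).

The term $l=-\tilde\beta$ belongs to $\Phi^\circ$. Its integrand is a unit times $\prod_{g\in\sigma_+}D_g$, and $\sigma_+=(\sigma\setminus\rho)\sqcup M$. By Lemma 1, this product has top degree on $V(\rho)$ and nonzero integral. So $\Phi^\circ\ne0$.

Extend $\omega$ by very negative values on $A\setminus\mathcal V$. Let $a''$ be the vertex of the simple polyhedron dual to $\kappa$. For a nonzero term of $\Phi_w$,
$$-\sum_g\omega_gl_g=\langle a'',w\rangle+\sum_{g\notin\kappa}l_g\bigl(\langle a'',g\rangle-\omega_g\bigr).$$
The brackets are positive, and the nonnegative integers $l_g$ ($g\notin\kappa$) determine $l$. So only finitely many terms have weight $-\sum\omega_gl_g$ below any given bound. The lowest-weight parts of $h(c,0)$ and $\Phi^\circ$ therefore exist, and their product is nonzero. This proves (3). ∎

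### Conclusion

Put $s=k$ in (2), multiply by $\tau^k/k!$, and sum over $k\geq0$. This gives
$$h\cdot b(\tau\partial_\tau)e^{\tau f}=P(c,x,\partial_x,\tau\partial_\tau)\,\partial_\tau e^{\tau f}.\tag{4}$$

Let $\xi=x^{w-\mathbf 1}\exp(\sum_jy_jx_j)$. On $\mathbb C[c,y,\tau,x^{\pm1}]\,\xi e^{\tau f}$, define a $\mathbb C[c,y,\tau]$-linear map $I$ by
$$I(x^u\xi e^{\tau f})=\Phi_{w+u}.$$
By (3), $I$ commutes with $\partial_\tau$ and kills all $x$-derivatives.

Multiply (4) by $\xi$, apply $I$, and integrate by parts. Differentiating $\xi$ produces negative powers only of the $x_j$ with $j\in J$. By Lemma 2(1), the right side therefore involves only powers $\tau^{-\gamma}$ with $\gamma\ge\alpha+1$, times logarithms.

Writing $h=\sum_u h_u(c)x^u$, the left side is $b(\tau\partial_\tau)\sum_{u\ge0}h_u(c)\Phi_{w+u}$. Take its part with $\tau$-exponent $-\alpha$ and $\varepsilon$-weighted $y$-degree zero. By Lemma 2(2), we obtain
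$$b(\tau\partial_\tau)\bigl(h(c,0)\Phi^\circ\bigr)=0 .$$
If $b(-\alpha)\ne0$, then $b(\tau\partial_\tau)$ is injective on $\tau^{-\alpha}\mathbb C[\log\tau]$. This contradicts Lemma 2(3), and proves (B). ∎

## 4. Proof of (C)

Let $f$ be nondegenerate, $s_0\in\mathcal P$ and $\lambda=\exp(2\pi is_0)$. Choose a line $f_t$ in $\mathbb C^A$ with $f_0=f$ that meets $\Omega$. Roots of the local Bernstein–Sato polynomial give nearby eigenvalues, by the theorem of Malgrange and Kashiwara [M], [K]. So (B) shows that $\lambda$ is a nearby eigenvalue of $f_t$ for all small $t\ne0$.

Take a smooth refinement of the dual fan of $\Gamma_+$ that does not subdivide the coordinate cones on which $N$ vanishes identically. Let $\pi:Y\to\mathbb A^n$ be the corresponding toric modification. It is an isomorphism outside $f_t^{-1}(0)$.

Put $F(t,x)=f_t(x)$. By nondegeneracy, the divisor of $F\circ\pi$ has normal crossings relative to $t$ along $\{0\}\times\pi^{-1}(0)$. By properness, the same holds over a neighbourhood of $(0,0)$. There, $F\circ\pi$ is locally independent of $t$ in suitable coordinates.

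Let $\mathcal K=\psi_{F,\lambda}\mathbb C$ be the $\lambda$-part of the nearby cycles of $F$. It is a shifted perverse sheaf. Nearby and vanishing cycles commute with proper direct image, so near $(0,0)$,
$$\mathcal K|_{t=t_0}=\psi_{f_{t_0},\lambda}\mathbb C,\qquad\psi_t\mathcal K=\mathcal K|_{t=0}.$$
The closed support of $\mathcal K$ contains $(t,0)$ for all small $t\neq0$. Hence some simple constituent of $\mathcal K$ has support $Z$ passing through $(0,0)$ and not contained in $\{t=0\}$.

The nearby cycles $\psi_t$ of this constituent are nonzero at a general point of each component of $Z\cap\{t=0\}$. Indeed, a transversal slice there reduces us to a nonzero local system on a punctured curve. Since $\psi_t$ is exact on perverse sheaves, $\psi_{f,\lambda}\mathbb C=\psi_t\mathcal K$ is nonzero in every neighbourhood of $0$. ∎

## 5. Cancellation of poles

From now on, fix any triangulation $S$ and a real number $q>1$.

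We have $Q_k\cap\mathbb Z^n=\{a\in\mathbb Z^n_{>0}:N(a)\ge k\}$. For such $a$, let $C(a,k)$ be the compact cone generated by the vertices $m$ with $\langle a,m\rangle=k$. For a function $\theta$ on the set of compact cones, put
$$R(\theta;T)=\sum_{k\ge1}\ \sum_{a\in Q_k\cap\mathbb Z^n}(1-q)^{n-\dim C(a,k)}\,\theta(C(a,k))\,q^{-\nu(a)}T^k .$$
For $E\in S$ contained in a compact cone, define
$$h_E(C)=\sum_{\sigma\in S,\ E\subset\sigma\subset C}q^{|\sigma|-|E|}(1-q)^{\dim C-|\sigma|}.$$

**Lemma 3.** *Let $\alpha\in\mathbb R$. Suppose that every diagonal $\sigma\in S$ with $\sigma\supset E$ and $\alpha(\sigma)=\alpha$ has a leaf outside $E$. Then $R(h_E;T)$ is a rational function with no pole on the circle $|T|=q^\alpha$.*

*Proof.* **Step 1: a complex of sheaves.** Let $\sigma\in S$ contain $E$. Call $a\in\mathbb Z^n$ *admissible for $\sigma$* if $\langle a,g\rangle\ge\phi_k(g)$ for all $g\in\sigma$, with equality for $g\in E$. Let $\sigma(a)$ be the set of $g\in\sigma$ for which equality holds. The modules
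$$\bigoplus_{a\text{ admissible}}z^a\,\textstyle\bigwedge^p\bigl(\sigma(a)^\perp\bigr)$$
on the charts $U_\sigma\cap V(E)$ glue to a coherent sheaf $\Omega^p_k$ on $V(E)$. This is a twisted sheaf of Danilov forms. The $\mathcal O$-linear differential
$$d=\sum_{i\notin\operatorname{supp}E}z^{e_i^*}\,e_i^*\wedge$$
makes $\Omega_k^\bullet$ a complex. Give the summand indexed by $(a,p)$ the degree $\nu(a)-p$. Then $d$ preserves degrees. Let $\mathcal H_k^j$ be the cohomology sheaves.

**Step 2: a leaf gives exactness.** Suppose $m\in\sigma\setminus E$ is a leaf of $\sigma$, with private coordinate $\ell$. Let $\iota_m$ be contraction with $m$.

The operator $H=z^{-e_\ell^*}\iota_m$ preserves the modules on $U_\sigma\cap V(E)$. Indeed, if $m\in\sigma(a)$, then $\iota_m$ kills the summand. Otherwise $a-e_\ell^*$ is admissible and $\sigma(a-e_\ell^*)\subset\sigma(a)\cup\{m\}$. We have
$$dH+Hd=\sum_{i\notin\operatorname{supp}E}m_i\,z^{e_i^*-e_\ell^*}.$$
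This function is regular on the chart. On $O_\sigma$ only the coordinates private to $m$ contribute, so it equals $1$ there. Hence all the $\mathcal H^j_k$ vanish along $O_\sigma$.

**Step 3: the Euler characteristic.** For $\sigma'\in S$ containing $E$, let $\mathcal O_{\sigma',k}$ be the sheaf on $V(\sigma')$ spanned on $U_\sigma$ by the admissible $z^a$ with $\sigma'\subset\sigma(a)$.

Its cohomology in weight $a$ is one-dimensional, in degree $0$, if $a\in Q_k$ and $a=\phi_k$ on $\sigma'$. It is zero otherwise. This is Demazure vanishing [CLS, §§9.1–9.3]. When $a=\phi_k$ on $\sigma'$, the weight-$a$ cohomology is the shifted reduced cohomology of the set $\{\phi_k-a>0\}$ in the quotient fan, and that set is convex or empty.

On each chart, for admissible $a$, the binomial theorem gives
$$\sum_p(-q)^p\dim\textstyle\bigwedge^p(\sigma(a)^\perp)=(1-q)^{n-|\sigma(a)|}=\displaystyle\sum_{E\subset\sigma'\subset\sigma(a)}q^{|\sigma'|-|E|}(1-q)^{n-|\sigma'|}.$$
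Computing with Čech complexes, we find that $\sum_p(-q)^p\chi(\Omega_k^p)_a$ equals $(1-q)^{n-\dim C(a,k)}h_E(C(a,k))$ for $a\in Q_k$, and equals $0$ for other $a$.

The cohomology groups of the sheaves $\Omega^p_k$ and $\mathcal H^j_k$ are finite graded $\mathbb C[z_1,\dots,z_n]$-modules, so they have Hilbert series in a variable $y$. The two hypercohomology spectral sequences give
$$R(h_E;T)=\sum_{i,j}(-1)^{i+j}\sum_{k\ge1}\operatorname{Hilb}\bigl(H^i(\mathcal H^j_k);y\bigr)\Big|_{y=1/q}\,T^k.\tag{5}$$

**Step 4: denominators.** For a maximal $\kappa\in S$, let $a_\kappa$ be the linear form equal to $\phi$ on $\kappa$. Choose $r\ge1$ with all $ra_\kappa$ integral. Then $r\phi$ defines a line bundle $L$ with global sections $z^{ra_\kappa}$, and $z^{ra_\kappa}$ generates $L$ on $U_\kappa$. Moreover $\mathcal H^j_{k+r}=\mathcal H^j_k\otimes L$.

Let $Z$ be the union of the supports of the $\mathcal H_k^j$. It is closed, and invariant under the one-parameter subgroup $\mathbf 1$. We claim that the sections $z^{ra_\kappa}$ with $\nu(a_\kappa)\ne\alpha$ have no common zero on $Z$.

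The subgroup $\mathbf 1$ contracts $\mathbb A^n$, and $X_S\to\mathbb A^n$ is proper. So a nonempty common zero locus would contain a fixed point. This point lies in an orbit $O_\sigma$ with $\sigma\supset E$ diagonal. By Step 2 and the hypothesis, $\alpha(\sigma)\neq\alpha$. Any maximal $\kappa\supset\sigma$ has $\nu(a_\kappa)=\alpha(\sigma)$, and its section does not vanish at the point. This proves the claim.

These sections and the $z_i$ therefore define a proper map from a neighbourhood scheme of $Z$, on which the $\mathcal H^j_k$ are defined, to a projective space over $\mathbb A^n$. By Serre's finiteness theorem, each $\bigoplus_{l\ge0}H^i(\mathcal H_k^j\otimes L^l)$ is a finite module over the polynomial ring on the $z_i$ and these sections. Thus the two-variable series in (5) is a Laurent polynomial divided by
$$(1-y)^n\prod_{\nu(a_\kappa)\ne\alpha}\bigl(1-y^{r\nu(a_\kappa)}T^r\bigr).$$
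Setting $y=1/q$ proves the lemma. ∎

## 6. Exponential sums on arbitrary faces

We now express the exponential sums attached to the compact faces, which need not be simplicial, through functions $h_E$ to which Lemma 3 applies.

### Standard facts

For compact cones $B\le C$, let $\gamma(B,C)$ and $\gamma^*(B,C)\in\mathbb Z[q]$ be Stanley's $g$-polynomials of the face interval $[B,C]$ and of its dual. We normalize intersection complexes to be the constant sheaf in degree $0$ on the open orbit. In Poincaré polynomials, $q$ has degree $2$.

**(F1)** [DL91], [Fi]. The stalk of $IC_{V(B)}$ along $O_C$ has Poincaré polynomial $\gamma(B,C)$. The variety $Y_C=\operatorname{Spec}\mathbb F_q[C\cap\mathbb Z^n]$ is stratified by the tori $T_B=\operatorname{Spec}\mathbb F_q[\mathbb Z^n\cap\operatorname{span}B]$, for $B\le C$. Along $T_B$, the cohomology sheaves of $IC_{Y_C}$ are geometrically constant, and lie in even degrees at most $\dim C-\dim B$. Their Poincaré polynomial and their Frobenius trace both equal $\gamma^*(B,C)$.

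**(F2)** [St, §8]. The matrices $\gamma(B,C)$ and $(-1)^{\dim C-\dim B}\gamma^*(B,C)$ are mutually inverse. So every function $\theta$ on compact cones satisfies
$$\theta=\sum_C\hat\theta(C)\,\gamma(C,\cdot),\qquad\text{where }\ \hat\theta(C)=\sum_{B\le C}(-1)^{\dim C-\dim B}\theta(B)\,\gamma^*(B,C).$$

**(F3)** [dCMM, Corollary C and Theorem D]. Let $E\in S$ lie in a compact cone $C$, and work in the lattice $\mathbb Z^n\cap\operatorname{span}C$. Consider the proper toric map $\varpi:V(E)\to U_C$ defined by $S|_C$. Then $R\varpi_*\mathbb Q$ is a direct sum of even shifts of the complexes $IC_{V(B)}$. The fibre over $O_B$ has Poincaré polynomial $\sum(q-1)^{\dim B-|\sigma|}$, summed over the $\sigma\supset E$ with carrier $B$.

This last polynomial equals $h_E(B)$. To see this, expand $q^{|\sigma|-|E|}=\sum_{E\subset\sigma'\subset\sigma}(q-1)^{|\sigma|-|\sigma'|}$. Then use that $\sum_{\sigma'\subset\sigma\subset B}(-1)^{\dim B-|\sigma|}$ is $1$ if $\sigma'$ has carrier $B$, and $0$ otherwise.

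By (F1)–(F3), the polynomial $\hat h_E(C)\in\mathbb Z[q]$ counts the summands of $R\varpi_*\mathbb Q$ supported at the torus-fixed point $o\in U_C$.

**(F4)** [AS], [DL91, Theorem 1.3]. Suppose $f$ has good reduction. Let $\Psi$ be a nontrivial additive character of $\mathbb F_q$, and let $t\in\mathbb F_q^\times$. Write $\bar f_B$ for the reduced face polynomial of $B$, with $\bar f_{\{0\}}=0$, and $\mathcal L_\Psi$ for the Artin–Schreier sheaf. Then the compactly supported cohomology of $(t\bar f_B)^*\mathcal L_\Psi$ on $T_B$ is concentrated in degree $\dim B$. Its dimension is $\operatorname{Vol}(B)$, the normalized lattice volume of $B\cap\{\phi\le1\}$.

### Rich cones

Call a compact cone $C$ *rich* if the following holds. For every $K\subset[n]$ and every rational $b\in\operatorname{span}C$ with $b_\ell=1$ for all $\ell\in K$, there is a simplex with carrier $C$ that has no $K$-leaf and whose span contains $b$. This simplex need not belong to $S$.

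**Lemma 4.** *Let $B$ be rich, and let $\sigma=E\sqcup\rho$ be a simplex, where $E\subset B$ spans $\operatorname{span}B$. Let $b\in\operatorname{span}\sigma$ be rational, with $b_\ell=1$ for $\ell\in K$. Suppose that no element of $\rho$ is a $(K\setminus\operatorname{supp}E)$-leaf of $\sigma$. Then there is a simplex with the same carrier as $\sigma$ that has no $K$-leaf and whose span contains $b$.*

*Proof.* Write $b=b'+b''$ with $b'\in\operatorname{span}B$ and $b''\in\operatorname{span}\rho$. Put $K'=K\setminus\operatorname{supp}\rho$. Then $b'_\ell=1$ for $\ell\in K'$. Let $E'$ be a simplex given by the richness of $B$ for $(K',b')$.

The set $E'\sqcup\rho$ is independent, has the same carrier as $\sigma$, and its span contains $b$. A $K$-leaf of it lying in $E'$ would be a $K'$-leaf of $E'$. Since $\operatorname{supp}E'=\operatorname{supp}E$, a $K$-leaf lying in $\rho$ would be a $(K\setminus\operatorname{supp}E)$-leaf of $\sigma$. Both are excluded. ∎

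Let $\operatorname{box}(E)$ be the number of lattice points $\sum_{g\in E}t_gg$ with all $0<t_g<1$. In particular $\operatorname{box}(\emptyset)=1$.

**Lemma 5.** *Suppose the polynomial $\hat h_E(C)$ is nonzero. If $\operatorname{box}(E)>0$, or if $E$ is a full-dimensional simplex of a rich cone, then $C$ is rich.*

*Proof.* Take $K$ and $b$ as in the definition of richness. Put $K_1=K\setminus\operatorname{supp}E$, and consider the function $W=\sum_{\ell\in K_1}z_\ell$ on $U_C$. It vanishes at $o$, because $b_\ell=1$ implies that the $\ell$-th coordinate is not identically zero on $C$.

By hypothesis, $R\varpi_*\mathbb Q$ has a skyscraper summand at $o$. So its vanishing cycles with respect to $W$ are nonzero at $o$. By proper base change, $W\circ\varpi$ has a critical point on the orbifold $V(E)$ lying in $\varpi^{-1}(o)$.

These critical points form a complete set. A positive multiple of $b$ defines a one-parameter subgroup that rescales $W$, and so preserves this set. Hence the set contains a fixed point, lying in some orbit $O_\sigma$.

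Then $\sigma\supset E$ has carrier $C$, and $b\in\operatorname{span}\sigma$. By (1), no element of $\sigma\setminus E$ is a $K_1$-leaf. Private coordinates of elements of $\sigma\setminus E$ lie outside $\operatorname{supp}E$, so no such element is a $K$-leaf either.

If $\operatorname{box}(E)>0$, no $m\in E$ has a private coordinate, since that coordinate of a box point would equal $t_m\notin\mathbb Z$. So $\sigma$ has no $K$-leaf. In the other case, apply Lemma 4. ∎

For $t\in\mathbb F_q^\times$, define
$$\theta_t(C)=(-1)^{\dim C}\sum_{x\in T_C(\mathbb F_q)}\Psi(t\bar f_C(x)).$$
For each rich cone $B$, choose a full-dimensional simplex $E_B\in S$ of $B$.

**Lemma 6.** *If $f$ has good reduction, then $\theta_t$ is a linear combination of the functions $h_{E_B}$ with $B$ rich.*

*Proof.* Let $C$ be a compact cone of dimension $d$. Consider
$$H^j=H^j_c\bigl(Y_C\otimes\overline{\mathbb F}_q,\ IC_{Y_C}\otimes(t\bar f_C)^*\mathcal L_\Psi\bigr).$$
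Since $Y_C$ is affine, Artin vanishing gives $H^j=0$ for $j<d$. Stratifying by the $T_B$ and using (F1) and (F4) gives $H^j=0$ for $j>d$.

By the trace formula, $\hat\theta_t(C)$ is therefore the trace of Frobenius on $H^d$. Taking Euler characteristics gives
$$\dim H^d=\sum_{B\le C}(-1)^{d-\dim B}\operatorname{Vol}(B)\,\gamma^*(B,C)\big|_{q=1}.$$

The volume of a simplex is the number of lattice points in its half-open parallelepiped. Also $h_E(B)|_{q=1}$ counts the full-dimensional simplices of $S|_B$ containing $E$. So $\operatorname{Vol}(B)=\sum_E\operatorname{box}(E)\,h_E(B)|_{q=1}$, and
$$\dim H^d=\sum_E\operatorname{box}(E)\,\hat h_E(C)\big|_{q=1}.$$
If $C$ is not rich, this vanishes by Lemma 5, and hence $\hat\theta_t(C)=0$. By (F2), $\theta_t$ is a combination of the functions $\gamma(C,\cdot)$ with $C$ rich.

Finally, for rich $B$, fact (F2) and Lemma 5 give
$$h_{E_B}=\gamma(B,\cdot)+\sum_{C>B,\ C\text{ rich}}\hat h_{E_B}(C)\,\gamma(C,\cdot).$$
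This system is unitriangular, so it can be solved for the $\gamma(B,\cdot)$. ∎

## 7. Proof of (A)

Assume that $f$ has good reduction, and let $\alpha$ be a real number with $-\alpha\notin\mathcal P$.

Let $B$ be rich, and let $\sigma\in S$ be diagonal with $\sigma\supset E_B$ and $\alpha(\sigma)=\alpha$. Then $\sigma$ has a leaf outside $E_B$. Otherwise Lemma 4, with $K=[n]$ and $b=\mathbf 1$, would give a leafless diagonal simplex with the same carrier. That simplex would have the same value of $\alpha$, contradicting $-\alpha\notin\mathcal P$.

By Lemmas 3 and 6, the series
$$R_t(T):=(-1)^nR(\theta_t;T)=\sum_{k\ge1}\sum_{a\in Q_k\cap\mathbb Z^n}q^{-\nu(a)}T^k\sum_{x\in(\mathbb F_q^\times)^n}\Psi\bigl(t\bar f_{C(a,k)}(x)\bigr)$$
is rational and has no pole on $|T|=q^\alpha$.

It remains to express $Z(s,\chi)$ through the $R_t$. Put $T=q^{-s}$, and split $\mathfrak p^n$ according to the valuation vector $a\in\mathbb Z^n_{>0}$ of $x$. Let $G$ be the compact face on which $a$ is minimal, and let $n_G$ be the number of zeros of $\bar f_G$ in $(\mathbb F_q^\times)^n$.

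Since $\bar f_G$ has no critical points on the torus, Hensel's lemma shows that this piece of the integral equals $q^{-n-\nu(a)}T^{N(a)}$ times:

- $(q-1)^n-n_G\,q(1-T)/(q-T)$, if $\chi=1$;
- $\sum_{x\in(\mathbb F_q^\times)^n}\chi(\bar f_G(x))$, if $\chi\ne1$ factors through $\mathbb F_q^\times$, with $\chi(0)=0$;
- $0$, for all other $\chi$.

We use two identities:
$$\sum_{t\ne0}\sum_x\Psi(t\bar f_G(x))=qn_G-(q-1)^n,\qquad\sum_{a\in\mathbb Z_{>0}^n}q^{-\nu(a)}=(q-1)^{-n}.$$
Summing over $a$ gives
$$q^n(q-T)\,Z(s,1)=(q-1)T-(1-T)\sum_{t\ne0}R_t(T).$$
For nontrivial $\chi$ factoring through $\mathbb F_q^\times$, it gives
$$q^n\Bigl(\sum_{t\ne0}\chi(t)^{-1}\Psi(t)\Bigr)Z(s,\chi)=\sum_{t\ne0}\chi(t)^{-1}R_t(T),$$
and the Gauss sum on the left is nonzero. Since $\alpha\ne1$, no $Z(s,\chi)$ has a pole with real part $-\alpha$. This proves the $p$-adic assertion.

For nondegenerate $f$, the function $Z_{\rm top}$ depends only on $\Gamma_+$ [DL92, Theorem 5.3]. So we may take $f$ with rational coefficients. By [DL92, Theorem 2.2], for almost all $p$, every pole of $Z_{\rm top}$ is a pole of $Z(s,1)$ over infinitely many unramified extensions of $\mathbb Q_p$. Good reduction holds for almost all $p$ and persists under these extensions. Hence every pole of $Z_{\rm top}$ lies in $\mathcal P$. ∎

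The Corollary follows by combining (A) with (C), and (A) with (B).
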